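\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\title[Von Neumann's inequality]{Von Neumann's inequality in unital
Banach algebras and a characterization of UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebra of bounded operators on a complex Banach
space $X$ has an equivalent unital algebra norm satisfying von
Neumann's inequality if and only if $X$ is a UMD space. Consequently,
a unital Banach algebra which satisfies von Neumann's inequality need
not be isomorphic to an algebra of Hilbert space operators. For every
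$n$ there is even a commutative semisimple counterexample which
satisfies the inequality in $n$ variables.
\end{abstract}

\maketitle

\section{Introduction}
In 1951 J. von Neumann \cite{vN} proved that if $a$ is a contraction
on a Hilbert space, then
\begin{equation}
\label{vn} \|P(a)\| \leq \sup_{|z|<1} |P(z)|
\end{equation}
for every polynomial $P.$ A unital Banach algebra is said to {\em
satisfy von Neumann's inequality} if (\ref{vn}) holds for all
elements of its closed unit ball. Every unital {\em operator algebra}
(closed algebra of Hilbert space operators) has this property. It is
an old question, see \cite{Di95,PPS}, whether a Banach algebra with
this property must be an operator algebra, at least up to a
bicontinuous isomorphism.

Two classical results point in the positive direction. C. Foia\c{s}
\cite{Fo} showed that if the algebra $\mathcal{L}(X)$ of bounded
operators on a complex Banach space $X$ satisfies von Neumann's
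inequality in the operator norm, then $X$ is a Hilbert space.
Moreover, the analogues of (\ref{vn}) in {\em all} numbers of
variables do force an algebra to be an operator algebra. This is due
to I. Craw and B. Cole in the commutative case (see \cite{Da}), and
to P. G. Dixon \cite{Di76} in general. The isometries of algebras
satisfying (\ref{vn}) were studied by J. Arazy \cite{Ar}.

In 1995 Dixon \cite{Di95} gave a negative answer to the {\em
non-unital} form of the question, in which (\ref{vn}) is required
only when $P(0)=0.$ His tool was the power series theorem of H. Bohr
\cite{Bo}. V. Paulsen, G. Popescu and D. Singh \cite{PPS} then showed
that every Banach algebra satisfies the non-unital inequality in some
equivalent norm. These arguments do not cover constant terms, which
force the unit ball to be invariant under M\"obius maps. To the best
of our knowledge, the unital question has remained open.

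Our starting point is the way in which A. Aytuna and P. Djakov
\cite{AD} (see also \cite{AAD}) obtain Bohr's inequality for general
bases of analytic functions. Absolute convergence gives an estimate
with an uncontrolled constant. They apply this estimate only to
$f-f(z_0),$ and use the Borel--Carath\'eodory inequality to bound
$f-f(z_0)$ by the amount by which the constant term fails to be
extremal. The uncontrolled constant is then absorbed by a change of
scale. We follow the same scheme one degree higher and in several
variables: the nonlinear part of a bounded function is majorized by
the amount by which its {\em linear} part fails to be extremal.

In this paper we answer the unital question in the negative, and we
determine what becomes of the theorem of Foia\c{s} under renorming.
We prove that $\mathcal{L}(X)$ has an equivalent unital algebra norm
satisfying (\ref{vn}) if and only if $X$ is a UMD space
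(Theorem~\ref{thm2}). Thus $\mathcal{L}(\ell^p),$ $1<p<\infty,$
$p\neq 2,$ becomes a counterexample after renorming, while
$\mathcal{L}(\ell^1)$ shows that the theorem of Paulsen, Popescu and
Singh has no unital analogue. We also prove that, for every $n,$ each
2-uniformly convex unital Banach algebra can be renormed to satisfy
von Neumann's inequality in $n$ variables (Theorem~\ref{thm1}). It
follows that no finite number of variables is enough to characterize
unital operator algebras, even among commutative semisimple algebras.

Section~2 contains the Bohr type estimate and a general construction
of norms. Uniformly convex algebras are treated in Section~3, and
algebras of operators on Banach spaces in Section~4.

\section{Preliminaries}
We write $\mathbb{D}$ for the open unit disc, $\mathbb{T}$ for the
unit circle, $e_1,\ldots,e_n$ for the standard basis of
$\mathbb{C}^n,$ and $\one=(1,\ldots,1).$ Throughout, $B$ is a complex
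algebra with identity $1\neq 0$ and a complete submultiplicative
norm. We do not assume that $\|1\|=1.$ A {\em von Neumann norm} on
$B$ is an equivalent submultiplicative norm $\tn{\cdot}$ such that
$\tn{1}=1$ and (\ref{vn}) holds in this norm whenever $\tn{a}\leq 1.$

For a polynomial $P$ in noncommuting variables $z_1,\ldots,z_n$ we
set
$$
\|P\|_\infty=\sup_{\mathbb{D}^n}|P|, \qquad \|P\|_u=\sup_T \|P(T)\|,
$$
where $T$ runs over the $n$-tuples of contractive square matrices of
any common size.

\begin{Definition}
Let $q=\sum_{k\geq 1} q_k$ be a formal power series in noncommuting
variables $z_1,\ldots,z_n,$ with $q_k$ homogeneous of degree $k.$ We
call $q$ a Schur series if, for every such $n$-tuple $T$ and every
$\zeta\in\mathbb{D},$ the series $\sum \zeta^k q_k(T)$ converges to a
contraction. We call $q$ a scalar Schur series if this holds for
$1\times 1$ matrices.
\end{Definition}

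Define a $k$-linear form $L_k$ on $\mathbb{C}^n$ by
$$
q_k=\sum L_k(e_{i_1},\ldots,e_{i_k})\, z_{i_1}\cdots z_{i_k},
$$
and let $L_k^{\rm sym}$ be its symmetrization. We write $q_1=\sum
\alpha_i z_i,$ and say that $q$ is {\em normalized} if $\alpha_1\geq
\cdots\geq\alpha_n\geq 0.$ This can always be achieved by rotating
and permuting the variables. For a normalized series we put
$$
\sigma=\alpha_1+\cdots+\alpha_n, \qquad \delta=1-\sigma .
$$
By the Schwarz lemma, $\delta\geq 0$ for scalar Schur series.

The first lemma is a multilinear form of Carath\'eodory's inequality.

\begin{Lemma}
\label{lem1} Let $k\geq 2,$ let $w^1,\ldots,w^k\in\mathbb{T}^n,$ and
suppose that $1-\re q_1(w^s)\leq\Theta$ for all $s.$ If $q$ is a
Schur series, then
$$|L_k(w^1,\ldots,w^k)|\leq 2\Theta.$$
If $q$ is a scalar Schur series, then $|L_k^{\rm
sym}(w^1,\ldots,w^k)|\leq 2(2e)^k\Theta.$
\end{Lemma}

\begin{proof}
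Let $F(\zeta)=\sum F_j\zeta^j$ be a matrix function with $\|F\|\leq
1$ in $\mathbb{D}.$ Then $I-\re F\geq 0,$ and
$$
\rho^jF_j=-\frac1\pi\int_0^{2\pi} \bigl(I-\re F(\rho
e^{i\theta})\bigr)e^{-ij\theta}\,d\theta, \qquad j\geq 1,\quad
0<\rho<1.
$$
The Cauchy--Schwarz inequality gives
\begin{equation}
\label{car} \|F_j\|\leq 2\,\|I-\re F_0\|, \qquad j\geq 1.
\end{equation}

Let $b_1,\ldots,b_k$ be an orthonormal basis of $\mathbb{C}^k,$ and
put $b_0=b_k.$ Define unitary matrices by $Sb_s=b_{s-1}$ and
$T_ib_s=w_i^s\,b_{s-1},$ $1\leq s\leq k.$ If $q$ is a Schur series,
then $F(\zeta)=S^{-1}q(\zeta T)/\zeta$ is contractive by the Schwarz
lemma. The matrix $F_0$ is diagonal with entries $q_1(w^s),$ while
$F_{k-1}=S^{-1}q_k(T)$ and $q_k(T)b_k=L_k(w^1,\ldots,w^k)\,b_k.$ So
the first assertion follows from (\ref{car}).

If $q$ is a scalar Schur series and $w$ lies in the convex hull of
the points $w^s,$ then (\ref{car}), applied to $q(\zeta w)/\zeta,$
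gives $|q_k(w)|\leq 2(1-\re q_1(w))\leq 2\Theta.$ Hence every term in
the polarization formula
$$
k!\,L_k^{\rm sym}(w^1,\ldots,w^k)=\sum_{J\subset\{1,\ldots,k\}}
(-1)^{k-|J|}\, q_k\Bigl(\sum_{s\in J}w^s\Bigr)
$$
has modulus at most $2k^k\Theta.$ It remains to use $k^k\leq e^k k!.$
\end{proof}

Now we pass to absolute values of coefficients and obtain our Bohr
type estimate.

\begin{Lemma}
\label{lem2} Let $0<r\leq 1/(22n),$ and let $y=(y_1,\ldots,y_n)\in
B^n$ with $\|y_i\|\leq r.$ Let $q$ be normalized. If $q$ is a Schur
series, or if $q$ is a scalar Schur series and the $y_i$ commute,
then
\begin{equation}
\label{bohr} \sum_{k\geq 2}\|q_k(y)\|\leq 500\,n^2 \Bigl(\delta
r^2+\sum_{j=2}^n\alpha_j\|y_j-y_1\|^2\Bigr).
\end{equation}
In particular, the series $q(y)=\sum q_k(y)$ converges absolutely.
\end{Lemma}

\begin{proof}
For $j\geq 2$ put $t_j=\|y_j-y_1\|/r\in[0,2],$ and choose
$\omega_j\in\mathbb{T}$ with $|\omega_j-1|=t_j.$ Set $w^1=\one$ and
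$w^j=\one+(\omega_j-1)e_j.$ Since $1-\re\omega_j=t_j^2/2,$ we have
$$
1-\re q_1(w^j)\leq\Theta:=\delta+\frac12\sum_{i=2}^n\alpha_it_i^2,
\qquad 1\leq j\leq n.
$$
For $j\geq 2$ let $x_j=(y_j-y_1)/(\omega_j-1),$ with $x_j=0$ if
$t_j=0,$ and let $x_1=y_1-x_2-\cdots-x_n.$ Then $y_i=\sum_jw_i^jx_j$
for all $i,$ and $\sum_j\|x_j\|\leq 2nr.$ By multilinearity,
$$
q_k(y)=\sum_{j_1,\ldots,j_k}L_k(w^{j_1},\ldots,w^{j_k})\,
x_{j_1}\cdots x_{j_k}.
$$
If the $y_i$ commute, then so do the $x_j,$ and we may replace $L_k$
by $L_k^{\rm sym}.$ In both cases Lemma~\ref{lem1} yields
$\|q_k(y)\|\leq 2\Theta(4enr)^k.$ As $4enr\leq 1/2,$ the sum over
$k\geq 2$ is at most $64e^2n^2r^2\Theta,$ which implies (\ref{bohr}).
\end{proof}

Constant terms will be removed by the M\"obius maps
$$
m_\lambda(z)=(\lambda+z)(1+\bar\lambda z)^{-1}
=\lambda+(1-|\lambda|^2)\sum_{k\geq 1}(-\bar\lambda)^{k-1}z^k, \qquad
\lambda\in\mathbb{D}.
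$$
Let $P$ be a polynomial in $n$ noncommuting variables, let
$\lambda\in\mathbb{D}^n,$ and suppose that
$\mu=P(\lambda)\in\mathbb{D}.$ We introduce the formal series
\begin{equation}
\label{qp} f=P\bigl(m_{\lambda_1}(z_1),\ldots,
m_{\lambda_n}(z_n)\bigr), \qquad q^{P,\lambda}=(f-\mu)(1-\bar\mu
f)^{-1}.
\end{equation}

\begin{Lemma}
\label{lem3} The series $q=q^{P,\lambda}$ is a Schur series if
$\|P\|_u\leq 1,$ and a scalar Schur series if $\|P\|_\infty\leq 1.$
If $y\in B^n,$ $\|y_i\|<1,$ $\sum\|q_k(y)\|<\infty$ and $\|q(y)\|<1,$
then
\begin{equation}
\label{mob} P\bigl(m_{\lambda_1}(y_1),\ldots,
m_{\lambda_n}(y_n)\bigr)=m_\mu(q(y)).
\end{equation}
\end{Lemma}

\begin{proof}
The maps $m_\lambda$ take contractive matrices to contractive
matrices, and $\sum\zeta^kq_k(T)$ is the Taylor series of
$m_{-\mu}(f(\zeta T)).$ This proves the first assertion.

Let $a$ be the left-hand side of (\ref{mob}). It is the sum of the
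absolutely convergent homogeneous expansion of $f$ at $y.$ Taking
Cauchy products in $q\,(1-\bar\mu f)=f-\mu$ we obtain $q(y)(1-\bar\mu
a)=a-\mu.$ Hence $(1+\bar\mu q(y))\,a=\mu+q(y),$ which is
(\ref{mob}).
\end{proof}

Let $\mathcal{Q}$ be the class of those Schur series in two variables
for which there are $c,c'\in\mathbb{C}^2$ and a $2\times 2$ matrix
$A$ such that the coefficient of every word $z_{i_1}\cdots z_{i_k}$
equals
\begin{equation}
\label{mark} c_{i_1}A_{i_1i_2}\cdots A_{i_{k-1}i_k}c'_{i_k}.
\end{equation}
The class $\mathcal{Q}$ contains $z_1.$ It is invariant under
rotations and interchange of the variables, and under multiplication
by unimodular constants.

\begin{Proposition}
\label{norm} Let $0<r\leq 1/44.$ Suppose that
$$\{\|y\|\leq r\}\subset V\subset\{\|y\|\leq 1/44\}\subset B,$$
and that $q(y_1,y_2)\in V$ for all $q\in\mathcal{Q}$ and $y_1,y_2\in
V.$ Then the Minkowski functional $\tn{\cdot}$ of the set
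$$
U=\{m_\lambda(y):\ \lambda\in\mathbb{D},\ y\in V\}
$$
is a von Neumann norm on $B,$ and $r\tn{a}\leq\|a\|\leq
(\|1\|+1)\tn{a}.$
\end{Proposition}

\begin{proof}
First we check that $q^{P,\lambda}\in\mathcal{Q}$ if $P=z_1z_2,$ or
if $P=\theta_1z_1+\theta_2z_2$ with $|\theta_1|+|\theta_2|\leq 1.$
These are Schur series by Lemma~\ref{lem3}. Put
$\rho_i=1-|\lambda_i|^2.$ The series $f-\mu$ of (\ref{qp}) has
coefficients of the form (\ref{mark}), with
$$
c=(\rho_1,\lambda_1\rho_2),\quad c'=(\lambda_2,1),\quad
A=\begin{pmatrix}-\bar\lambda_1&\rho_2\\0&-\bar\lambda_2
\end{pmatrix}
$$
in the first case, and with $c=(\theta_1\rho_1,\theta_2\rho_2),$
$c'=(1,1),$ $A={\rm diag}(-\bar\lambda_1,-\bar\lambda_2)$ in the
second. If $\theta=(1-|\mu|^2)^{-1},$ then
$$q^{P,\lambda}=\theta\sum_{j\geq 1}(\bar\mu\theta)^{j-1}(f-\mu)^j.$$
So $q^{P,\lambda}$ also has the form (\ref{mark}), with $c$ replaced
by $\theta c$ and $A_{ij}$ by $A_{ij}+\bar\mu\theta\,c_i'c_j.$

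By Lemmas~\ref{lem2} and~\ref{lem3}, it follows that $U$ is
absolutely convex and closed under products. It contains the ball of
radius $r$ and lies in the ball of radius $\|1\|+1.$ Thus
$\tn{\cdot}$ is a submultiplicative norm with the stated bounds.
Since $\lambda 1\in U$ for $\lambda\in\mathbb{D},$ we have
$\tn{1}=1.$

The set $V$ is invariant under rotations, and
$m_\nu(m_\lambda(z))=m_{\lambda'}(\omega z)$ for suitable
$\lambda'\in\mathbb{D}$ and $\omega\in\mathbb{T}.$ Hence
$m_\nu(U)\subset U$ for $\nu\in\mathbb{D}.$ Therefore $\tn{b(a)}\leq
1$ whenever $b$ is a finite Blaschke product and $\tn{a}<1.$ By a
theorem of Carath\'eodory \cite[Theorem I.2.1]{Ga}, a polynomial $P$
with $\|P\|_\infty\leq 1$ is a locally uniform limit in $\mathbb{D}$
of finite Blaschke products. The spectrum of $a$ lies in
$\mathbb{D},$ so $\tn{P(a)}\leq 1.$ The case $\tn{a}=1$ follows by
continuity.
\end{proof}

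\section{Von Neumann's inequality in uniformly convex algebras}

A norm is called {\em 2-uniformly convex} if, for some
$\kappa\in(0,1],$
\begin{equation}
\label{uc} \|x+y\|^2+\kappa\|x-y\|^2\leq 2\|x\|^2+2\|y\|^2 \qquad
\text{for all } x,y.
\end{equation}
The norm of $L^p,$ $1<p\leq 2,$ satisfies (\ref{uc}) with
$\kappa=p-1$ (see \cite{BCL}). In the next proof the gain in
(\ref{uc}) pays for the nonlinear terms. A similar balance appears in
B. Polyak's convexity principle for images of small balls \cite{Po}.

\begin{Theorem}
\label{thm1} Suppose that $B,$ as a Banach space, has an equivalent
2-uniformly convex norm. Then for every $n$ there is a von Neumann
norm on $B$ such that
\begin{equation}
\label{n1} \tn{P(a_1,\ldots,a_n)}\leq\|P\|_u
\end{equation}
for all polynomials $P$ in $n$ noncommuting variables and all $a_i$
with $\tn{a_i}\leq 1.$ If the $a_i$ commute, then moreover
\begin{equation}
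\label{n2} \tn{P(a_1,\ldots,a_n)}\leq\|P\|_\infty .
\end{equation}
\end{Theorem}

\begin{proof}
We may assume that $n\geq 2.$ After multiplying the 2-uniformly
convex norm by a constant, we may also assume that it is the
submultiplicative norm of $B.$ Put
$$r=\frac{\kappa}{2000\,n^3}, \qquad V=\{y\in B:\ \|y\|\leq r\}.$$

First we show that
\begin{equation}
\label{inv} q(y_1,\ldots,y_n)\in V \quad \text{for } y_i\in V,
\end{equation}
provided that $q$ is a Schur series, or that $q$ is a scalar Schur
series and the $y_i$ commute. We may suppose that $q$ is normalized.
By (\ref{uc}),
$$\|y_1+y_j\|\leq 2r-\frac{\kappa}{4r}\,\|y_j-y_1\|^2.$$
Since $\alpha_1\geq\alpha_j,$ the element $q_1(y)-\sum_{j\geq
2}\frac{\alpha_j}{n}(y_1+y_j)$ is a combination of the $y_i$ with
nonnegative coefficients, whose sum is $\sigma-\frac2n\sum_{j\geq
2}\alpha_j.$ Consequently,
$$
\|q_1(y)\|\leq\sigma r-\frac{\kappa}{4nr}\sum_{j\geq
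2}\alpha_j\|y_j-y_1\|^2 \leq r-\frac{\kappa}{4nr}\Bigl(\delta
r^2+\sum_{j\geq 2}\alpha_j\|y_j-y_1\|^2\Bigr).
$$
As $\kappa/(4nr)=500n^2,$ adding (\ref{bohr}) gives (\ref{inv}).

In particular Proposition~\ref{norm} applies, and we get a set $U$
and a von Neumann norm $\tn{\cdot}.$ Let $\tn{a_i}<1.$ Then $a_i\in
U,$ say $a_i=m_{\lambda_i}(y_i)$ with $y_i\in V.$ If the $a_i$
commute, then so do the elements $y_i=m_{-\lambda_i}(a_i).$ Suppose
that $\|P\|_u<1,$ or that the $a_i$ commute and $\|P\|_\infty<1.$ By
Lemmas~\ref{lem2} and~\ref{lem3} and by (\ref{inv}),
$$P(a_1,\ldots,a_n)=m_\mu\bigl(q^{P,\lambda}(y)\bigr)\in U.$$
Now (\ref{n1}) and (\ref{n2}) follow by homogeneity in $P$ and
continuity in the $a_i.$
\end{proof}

\begin{Corollary}
\label{cor1} Let $1<p<4/3,$ and let $B$ be the convolution algebra
$L^p(\mathbb{R}/\mathbb{Z})$ with an identity adjoined. Then $B$ is
commutative and semisimple, and for every $n$ it has a von Neumann
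norm satisfying (\ref{n2}). However, $B$ is not isomorphic to an
operator algebra.
\end{Corollary}

\begin{proof}
The Fourier coefficients separate the elements of $L^p,$ so $B$ is
semisimple. The norm $(|\lambda|^2+\|f\|_p^2)^{1/2}$ of $\lambda+f$
satisfies (\ref{uc}), so Theorem~\ref{thm1} applies.

Let $X_1,\ldots,X_N$ be Hilbert space contractions and let $(u_{ij})$
be a unitary matrix. The operator $\sum u_{ij}X_iX_j$ is the product
of a row, a unitary and a column, so its norm is at most $N.$ If $B$
were isomorphic to an operator algebra, there would therefore be a
constant $K,$ independent of $N,$ with
\begin{equation}
\label{oa} \Bigl\|\sum_{i,j=1}^N u_{ij}\,x_i*x_j\Bigr\|_p\leq KN
\qquad \text{whenever } \|x_i\|_p\leq 1.
\end{equation}

Take $N\geq 3$ odd, let $\omega$ be a primitive $N$-th root of unity,
and put $u_{ij}=N^{-1/2}\omega^{(i+j)^2}.$ This matrix is unitary,
because $(i+j)^2=i^2+2ij+j^2$ and $\omega^2$ is also primitive. Let
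$x_j$ be $N^{1/p}$ times the indicator function of $[j/N,(j+1)/N).$
Then $x_i*x_j$ is continuous and piecewise linear. It equals
$N^{2/p-1}$ at the node $(i+j+1)/N$ and vanishes at the other nodes
$s/N.$ Hence the sum in (\ref{oa}) is $N^{2/p-1/2}\,\Psi,$ where
$\Psi$ is piecewise linear with unimodular values at all nodes. We
have $\|\Psi\|_p\geq\|\Psi\|_1\geq\int_0^1|1-2t|\,dt=1/2.$ Since
$2/p-1/2>1,$ this contradicts (\ref{oa}) for large $N.$
\end{proof}

\section{Operators on UMD spaces}

All martingales below are defined on finite probability spaces. We
write $\E_k$ for the conditional expectations, $df_k=f_k-f_{k-1},$
and $\|\cdot\|_2$ for the norm of vector-valued $L^2.$ A martingale
is {\em dyadic} if it is defined on $\{-1,1\}^N$ with the uniform
measure and the coordinate filtration.

\begin{Definition}
A Banach space $X$ is a UMD space if there is a constant $\beta\geq
1$ such that, for all $X$-valued martingales and all signs
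$\varepsilon_k=\pm 1,$
\begin{equation}
\label{umd} \Bigl\|\sum_{k=1}^N\varepsilon_k\,df_k\Bigr\|_2\leq
\beta\,\|f_N\|_2 .
\end{equation}
\end{Definition}

We need the following standard facts \cite[Section 4.2]{HNVW}.
\begin{itemize}
\item[(U1)] If (\ref{umd}) holds for all dyadic martingales with
$f_0=0,$ then $X$ is a UMD space.
\item[(U2)] If $X$ is a UMD space then, after enlarging $\beta,$
inequality (\ref{umd}) holds both in $X$ and in $X^*$ for all
predictable complex multipliers with $|\varepsilon_k|\leq 1.$
\item[(U3)] The spaces $L^p$ and $\ell^p,$ $1<p<\infty,$ are UMD
spaces, and $\ell^1$ is not.
\end{itemize}
In what follows $\beta$ is the constant from (U2).

In general no ball of $\mathcal{L}(X)$ is invariant under
$\mathcal{Q}.$ We shall prove instead that all iterated compositions
of series from $\mathcal{Q}$ stay bounded on a small ball. The next
lemma turns one such operation into a step of a martingale.

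\begin{Lemma}
\label{step} There is an absolute constant $C\geq 1$ with the
following property. Let $q\in\mathcal{Q}$ be normalized, let $0<R\leq
10^{-5}/C,$ and let $y_1,y_2\in\mathcal{L}(X)$ have norms at most
$R.$ Give the points of $\{1,2\}$ the probabilities
$\pi_i=\alpha_i/\sigma$ (any probabilities if $\sigma=0$). Then there
are $y_0\in\mathcal{L}(X)$ with $\|y_0\|\leq R/4,$ numbers
$\eta,\gamma,$ and scalar functions $g,g'$ on $\{1,2\}$ with mean
zero, such that:

(i) $|\eta|,|g|,|g'|\leq C$ and $|\gamma|+\E|g|^2+\E|g'|^2\leq
C\delta;$

(ii) for every $x\in X$ there is $u:\{1,2\}\to X$ such that, with
$v(i)=y_iu(i)$ and $\bar v=\E v,$
\begin{align}
\label{s1} q(y_1,y_2)\,x&=\delta\,y_0x+\sigma\bar v,\\
\label{s2} u-x&=\eta\,(v-\bar v)+(\gamma+g)\,\bar v+
\E\bigl(g'(v-\bar v)\bigr).
\end{align}
\end{Lemma}

\begin{proof}
Suppose first that $\alpha_2\leq\delta.$ By Lemma~\ref{lem2},
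$$\|q(y)-q_1(y)\|\leq 2000\,(\delta R^2+4\alpha_2R^2)\leq
\delta R/4.$$
Thus $q(y)=q_1(y)+\delta y_0$ with $\|y_0\|\leq R/4,$ and we take
$u\equiv x$ and $\eta=\gamma=g=g'=0.$

Now let $\alpha_2>\delta.$ Then $\sigma\geq 2/3,$ $\pi_1\geq 1/2$ and
$\delta<\alpha_2\leq\pi_2.$ We take $y_0=0.$ Write $L=L_2.$ In the
notation of (\ref{mark}) we have $\alpha_i=c_ic_i'\neq 0,$ and we put
$$D_{ij}=L(e_i,e_j)/\alpha_i=A_{ij}c_j'/c_i'.$$
The coefficient of $z_{i_1}\cdots z_{i_k}$ in $q$ is then
$\alpha_{i_1}D_{i_1i_2}\cdots D_{i_{k-1}i_k}.$ If vectors of
$\mathbb{C}^2$ are regarded as functions on $\{1,2\},$ then
$L(w,w')=\sigma\,\E(w\cdot Dw').$

Let $h=e_2-\pi_2\one,$ so that $\E h=0,$ $\E h^2=\pi_1\pi_2$ and
$|h|\leq 1.$ Set
$$
\gamma=\frac{L(\one,\one)}{\sigma},\quad
\eta=\frac{L(h,h)}{\sigma\pi_1\pi_2},\quad
g=\frac{L(h,\one)}{\sigma\pi_1\pi_2}\,h,\quad
g'=\frac{L(\one,h)}{\sigma\pi_1\pi_2}\,h .
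$$
Expanding in the orthogonal basis $\one,h$ we find $D\one=\gamma+g$
and $Dh=\eta h+\E(g'h).$ So the right-hand side of (\ref{s2}) is $Dv$
for every $v:\{1,2\}\to X.$

To prove (i) we apply Lemma~\ref{lem1} with $k=2$ to the points
$\one$ and $\one+(\omega-1)e_2,$ where $\omega\in\mathbb{T}$ and
$|\omega-1|=t\in(0,2].$ It gives $|L(\one,\one)|\leq 2\delta$ and
$$
|L(e_2,\one)|,\ |L(\one,e_2)|\leq\frac{4\delta+\alpha_2t^2}{t},
\qquad |L(e_2,e_2)|\leq\frac{4(2\delta+\alpha_2t^2)}{t^2}.
$$
In the first estimate take $t=\sqrt{\delta/\alpha_2}$ (or $t\to 0$ if
$\delta=0$), and in the second take $t=2.$ We obtain the bounds
$5\sqrt{\delta\alpha_2}$ and $6\alpha_2.$ Hence
$$
|L(h,\one)|,\ |L(\one,h)|\leq 7\sqrt{\delta\pi_2},\qquad |L(h,h)|\leq
18\pi_2 .
$$
Since $\sigma\pi_1\geq 1/3$ and $\delta\leq\pi_2,$ this implies (i)
with an absolute constant $C.$

By (i), $D$ has norm at most $6C$ on $X^2$ with the maximum norm. Let
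$Z={\rm diag}(y_1,y_2).$ As $6CR<1,$ we can define $u=\sum_{k\geq
0}(DZ)^k(x,x).$ Then $u-x=Dv,$ which is (\ref{s2}). The formula for
the coefficients of $q$ gives $q(y)x=\alpha_1v(1)+\alpha_2v(2),$
which is (\ref{s1}).
\end{proof}

The four terms in (\ref{s2}) will be summed by a standard argument
for martingale paraproducts.

\begin{Lemma}
\label{para} Let $X$ be a UMD space and $(v_k)_{k=0}^N$ an $X$-valued
martingale. Let $G,G'$ be scalar martingales with $G_0=G_0'=0$ and
differences $g_k,g_k',$ and let $\eta_k,\gamma_k$ be predictable
scalars. Put
\begin{equation}
\label{W} W_k=|G_k|^2+|G_k'|^2+\sum_{j\leq
k}\bigl(|\gamma_j|+|g_j|^2+|g_j'|^2\bigr).
\end{equation}
If $M\geq 1,$ and $|\eta_k|\leq M,$ $W_k\leq M$ for all $k,$ then
$$
\Bigl\|\sum_{k=1}^N\bigl(\eta_k\,dv_k+(\gamma_k+g_k)v_{k-1}
+\E_{k-1}(g_k'\,dv_k)\bigr)\Bigr\|_2\leq 9M\beta\,\|v_N\|_2 .
$$
\end{Lemma}

\begin{proof}
By (U2), $\|\sum\eta_k\,dv_k\|_2\leq M\beta\|v_N\|_2.$ By Doob's
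maximal inequality, $\|\sum\gamma_kv_{k-1}\|_2\leq 2M\|v_N\|_2.$
Next,
$$
\sum g_kv_{k-1}=G_Nv_N-\sum G_{k-1}\,dv_k-\sum g_k\,dv_k .
$$
The last sum is the average of $(\sum\varepsilon_kg_k)
(\sum\varepsilon_k\,dv_k)$ over all choices of signs. By the
Cauchy--Schwarz inequality and (U2), each of the three terms on the
right has norm at most $\sqrt{M}\beta\|v_N\|_2.$ Thus
\begin{equation}
\label{pp} \Bigl\|\sum g_kv_{k-1}\Bigr\|_2\leq 3M\beta\,\|v_N\|_2 .
\end{equation}
Finally, for every $X^*$-valued function $w,$
$$
\E\Bigl\langle\sum\E_{k-1}(g_k'\,dv_k),\,w\Bigr\rangle
=\E\Bigl\langle v_N,\,\sum g_k'\,\E_{k-1}w\Bigr\rangle .
$$
Applying (\ref{pp}) in $X^*,$ with $G'$ in place of $G,$ we see that
the remaining term also has norm at most $3M\beta\|v_N\|_2.$
\end{proof}

In the opposite direction, von Neumann's inequality implies an
inequality for martingales. A related connection between quadratic
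forms and the UMD property was found by N. Kalton, S. Konyagin and L.
Vesel\'y \cite{KKV}.

\begin{Lemma}
\label{nec} Let $\tn{\cdot}$ be a von Neumann norm on $B.$ Then, for
every dyadic $B$-valued martingale $(Y_k)_{k=0}^N$ and all signs
$\varepsilon_k,$
$$
\tn{\,\E\textstyle\sum_{k=1}^N\varepsilon_k\,(dY_k)^2\,}\leq\max
\tn{Y_N}^2 .
$$
\end{Lemma}

\begin{proof}
We may assume that $\tn{Y_N}\leq 1.$ For $\lambda\in(-1,1)$ the maps
$m_{\pm\lambda}$ preserve the closed unit ball, by (\ref{vn}) applied
to their Taylor polynomials. By convexity, the operation
$$
Q_\lambda(a,b)=m_{-\lambda}\Bigl(\frac{m_\lambda(a)+
m_\lambda(b)}{2}\Bigr)
$$
preserves it too. Expanding at the origin we get
$$
Q_\lambda(a,b)=\frac{a+b}{2}-\lambda\Bigl(\frac{a-b}{2}\Bigr)^2+
\text{terms of degree at least three}.
$$
Fix $\lambda_1,\ldots,\lambda_N\in(-1,1).$ For $\zeta\in\mathbb{D}$
put $F_N(\zeta)=\zeta Y_N,$ and define backwards
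$F_{k-1}=Q_{\lambda_k}(F_k^+,F_k^-),$ where $F_k^\pm$ are the values
of $F_k$ when the $k$-th coordinate is $\pm 1.$ Each $F_k$ is
holomorphic in $\zeta$ with values in the closed unit ball, and by
induction
$$
F_k(\zeta)=\zeta\,Y_k-\zeta^2\,\E_k\sum_{j>k}\lambda_j(dY_j)^2
+O(\zeta^3).
$$
Apply Cauchy's inequality to $F_0$ and let
$\lambda_k\to\varepsilon_k.$
\end{proof}

\begin{Theorem}
\label{thm2} Let $X\neq\{0\}$ be a complex Banach space. The algebra
$\mathcal{L}(X)$ has a von Neumann norm if and only if $X$ is a UMD
space. In that case the norm can be chosen so that
$$\tfrac12\,\|a\|\leq\tn{a}\leq C'\beta\,\|a\|,$$
where $C'$ is an absolute constant.
\end{Theorem}

\begin{proof}
Suppose that $X$ is a UMD space. With $C$ from Lemma~\ref{step}, put
$R=10^{-5}/(C^2\beta),$ and define
$$
V_0=\{\|y\|\leq R/4\},\qquad V_{j+1}=\{q(y_1,y_2):\
q\in\mathcal{Q},\ y_1,y_2\in V_j\}.
$$
We show by induction that $V_j\subset\{\|y\|\leq R\}.$ By
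Lemma~\ref{lem2}, this also shows that $V_{j+1}$ is well defined. The
sets $V_j$ increase, so Proposition~\ref{norm} can then be applied to
$V=\bigcup V_j$ with $r=R/4,$ and it gives the required norm.

Assume the assertion for $V_j,$ and fix $y\in V_{j+1}$ and $x\in X.$
First we attach to $y$ a finite tree with transition probabilities.
An element of $V_0$ is represented by a single leaf labelled by that
element. For an element $q(y_1,y_2)\in V_{i+1},$ with $y_1,y_2\in
V_i,$ we may take $q$ normalized, since $V_i$ is invariant under
rotations. Its tree begins with a node labelled $q(y_1,y_2).$ From
there we move
\begin{itemize}
\item with probability $\delta$ to a leaf labelled by the operator
$y_0$ of Lemma~\ref{step};
\item with probability $\sigma$ to an auxiliary node, and from it,
with probabilities $\pi_1$ and $\pi_2,$ to the roots of the trees of
$y_1$ and $y_2.$
\end{itemize}
Branches of probability zero are deleted. In the tree of $y,$ all
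labels other than that of the root have norm at most $R,$ and the
labels of the leaves have norm at most $R/4.$ We consider the random
path from the root, with its natural filtration. A path stays at a
leaf once it arrives there, and $N$ denotes the height of the tree.

Next we assign two vectors $u,v\in X$ to each node, starting with
$u=x$ at the root. At a node with label $Y$ we always set $v=Yu.$ If
this node is not a leaf, we apply Lemma~\ref{step}(ii) to its vector
$u.$ Its children inherit $u$ unchanged. The auxiliary child receives
$v=\bar v,$ and the children of the auxiliary node receive the
vectors $u(1)$ and $u(2).$ Along the random path we obtain processes
$u_k,v_k$ with $u_0=x$ and $v_0=yx.$ By (\ref{s1}), $(v_k)$ is a
martingale, and by (\ref{s2}),
\begin{equation}
\label{du} u_k-u_{k-1}=\eta_k\,dv_k+(\gamma_k+g_k)v_{k-1}
+\E_{k-1}(g_k'\,dv_k).
\end{equation}
Here $\eta_k,\gamma_k,g_k,g_k'$ are given by Lemma~\ref{step} at the
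moves out of auxiliary nodes, and are zero at all other moves. Thus
$\eta_k,\gamma_k$ are predictable, and $g_k,g_k'$ are differences of
martingales $G,G'$ starting at zero.

The probability of visiting an auxiliary node, multiplied by the
corresponding $\delta,$ does not exceed the probability of the leaf
which has the same parent. These leaves are distinct, so
Lemma~\ref{step}(i) gives
\begin{equation}
\label{carl} \E\sum_{k=1}^N\bigl(|\gamma_k|+|g_k|^2+|g_k'|^2\bigr)
\leq C .
\end{equation}
Define $W_k$ by (\ref{W}). Let $\tau$ be the first $k$ with $W_k>4C,$
and $\tau=N$ if there is none. By (\ref{carl}) and the orthogonality
of martingale differences, $\E W_\tau\leq 2C.$ Hence the event
$\{W_\tau>4C\}$ has probability at most $1/2.$ The process $W$
changes only at the moves out of auxiliary nodes. Therefore at time
$\tau$ the path is at a labelled node other than the root, and
outside the above event it is at a leaf. If $Y$ is the label reached
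at time $\tau,$ then
\begin{equation}
\label{lab} v_\tau=Yu_\tau,\qquad \|Y\|\leq R,\qquad \E\|Y\|\leq
\frac R4+\frac R2 .
\end{equation}

By Lemma~\ref{step}(i), $W_k\leq 25C^2$ for all $k\leq\tau.$ We sum
(\ref{du}) up to time $\tau$ and apply Lemma~\ref{para}, with
$M=25C^2,$ to the stopped processes. This gives
$$
\|u_\tau-x\|_2\leq 225\,C^2\beta\,\|v_\tau\|_2\leq
225\,C^2\beta R\,\|u_\tau\|_2\leq\tfrac18\,\|u_\tau\|_2,
$$
so $\|u_\tau-x\|_2\leq\|x\|/4.$ Now (\ref{lab}) implies
$$
\|yx\|=\|\E v_\tau\|\leq\E\|Y\|\cdot\|x\|+R\,\|u_\tau-x\|_2\leq
R\,\|x\| .
$$
The induction is complete, and the sufficiency is proved.

Conversely, suppose that $\mathcal{L}(X)$ has a von Neumann norm. Fix
$x_0\in X$ and $x_0^*\in X^*$ with $\|x_0\|=\|x_0^*\|=x_0^*(x_0)=1,$
and let $X_0=\ker x_0^*.$ It is enough to show that $X_0$ is a UMD
space. We write $x\otimes x^*$ for the operator $z\mapsto x^*(z)x.$

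Let $(f_k)$ be a dyadic martingale in $X_0$ with $f_0=0$ and
$\|f_N\|\leq 1,$ and put $\tilde f_k=\sum_{j\leq
k}\varepsilon_j\,df_j.$ At each point of the probability space take a
norming functional of $\tilde f_N$ and compose it with the projection
$I-x_0\otimes x_0^*.$ We obtain an $X^*$-valued function $w$ with
$\|w\|\leq 2,$ $w(x_0)=0$ and $\langle\tilde f_N,w\rangle=\|\tilde
f_N\|.$ Let $w_k=\E_kw$ and
$$Y_k=f_k\otimes x_0^*+x_0\otimes w_k .$$
Then $\|Y_N\|\leq 3$ and $x_0^*\bigl((dY_k)^2x_0\bigr)=\langle
df_k,dw_k\rangle.$ Hence
$$
\E\|\tilde f_N\|=\E\sum\varepsilon_k\langle df_k,dw_k\rangle
=x_0^*\Bigl(\E\sum\varepsilon_k(dY_k)^2x_0\Bigr).
$$
By Lemma~\ref{nec}, the equivalence of the norms and homogeneity,
there is $K\geq 1$ such that
\begin{equation}
\label{linf} \E\|\tilde f_N\|\leq K\max\|f_N\|
\end{equation}
for all dyadic martingales in $X_0$ with $f_0=0$ and all signs.

It remains to pass from (\ref{linf}) to (\ref{umd}). We use the
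stopping time argument of D. Burkholder \cite{Bu}. Denote maximal
functions by a star. Let $\rho=1/(72K)$ and $t>0,$ and put
\begin{align*}
\tau_1&=\min\{k:\ \|\tilde f_k\|>t\},\\
\tau_2&=\min\{k:\ \|f_k\|>\rho t \ \text{ or }\ \|df_{k+1}\|>2\rho
t\},
\end{align*}
where $\min\emptyset=N$ and $df_{N+1}=0.$ These are stopping times,
because $\|df_{k+1}\|$ is predictable for dyadic martingales. The
martingale $F_k=\sum_{j\leq k,\ \tau_1<j\leq\tau_2}df_j$ is bounded
by $4\rho t$ and vanishes outside the event $\{\tilde f^*>t\}.$ This
event is a disjoint union of dyadic atoms determined at time
$\tau_1.$ Applying (\ref{linf}) on each of them, and then Doob's weak
type inequality, we get
$$\mathbb{P}(\tilde F^*>t)\leq 4K\rho\,\mathbb{P}(\tilde f^*>t).$$
If $\tilde f^*>3t$ and $f^*\leq\rho t,$ then $\tau_2=N$ and $\|\tilde
f_{\tau_1}\|\leq 2t,$ so $\tilde F^*>t.$ Consequently,
$$
\mathbb{P}(\tilde f^*>3t)\leq\mathbb{P}(f^*>\rho t)
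+\tfrac1{18}\,\mathbb{P}(\tilde f^*>t).
$$
Multiplying by $2t$ and integrating, we obtain $\|\tilde
f^*\|_2^2\leq 18\rho^{-2}\|f^*\|_2^2.$ Doob's maximal inequality now
gives (\ref{umd}) for dyadic martingales with $f_0=0,$ and $X_0$ is a
UMD space by (U1).
\end{proof}

\begin{Corollary}
\label{cor2} If $X$ is a UMD space which is not isomorphic to a
Hilbert space, then $\mathcal{L}(X)$ has a von Neumann norm but is
not isomorphic to an operator algebra. This applies to $X=\ell^p,$
$1<p<\infty,$ $p\neq 2.$ The algebra $\mathcal{L}(\ell^1)$ has no von
Neumann norm.
\end{Corollary}

\begin{proof}
In view of Theorem~\ref{thm2} and (U3), only the following classical
observation is needed. Let $\Phi$ be a bounded injective homomorphism
of $\mathcal{L}(X)$ into the operators on a Hilbert space $H.$ With
$x_0,x_0^*$ as above, take $\xi\neq 0$ in the range of the idempotent
$\Phi(x_0\otimes x_0^*).$ Then
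$$\Phi(x_0\otimes x^*)\,\Phi(x\otimes x_0^*)\,\xi=x^*(x)\,\xi,
\qquad x\in X,\ x^*\in X^*.$$
So $x\mapsto\Phi(x\otimes x_0^*)\xi$ is an isomorphic embedding of
$X$ into $H.$
\end{proof}

A von Neumann norm restricts to every closed subalgebra containing
the identity. Hence Theorem~\ref{thm2} provides such norms on the
algebras of Fourier multipliers of $L^p,$ $1<p<\infty.$ Through the
left regular representation, it provides them also on every unital
Banach algebra whose underlying space is UMD. We do not know whether,
conversely, every unital Banach algebra satisfying von Neumann's
inequality is isomorphic to an algebra of operators on a UMD space.

\end{document}
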